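\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{Symmetry and uniqueness of gravitational bounces\\ and static stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Static potentials of barotropic perfect fluids correspond to Riemannian solutions of the Einstein--scalar field equations. In dimension four such solutions are the bounces that govern the decay of a false vacuum, and Coleman and De Luccia assumed in 1980 that the dominant bounce is $O(4)$-invariant. We prove this for all quartic double-well potentials when the false vacuum is Minkowski space. When it is anti-de Sitter space, we prove it provided the two wells are at most a reduced Planck mass apart. In fact there is at most one bounce, with no restriction on its topology or its action. The same theorem shows, in every dimension, that a static fluid star whose adiabatic index obeys an explicit lower bound is spherically symmetric.
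\end{abstract}

\section{Introduction}

Let $(M,g_M)$ be a Riemannian manifold of dimension $n\ge3$, and let $f$ be a positive function on $M$. If $\rho$ and $\gamma$ are the energy density and the stress tensor of the static metric $-f^2dt^2+g_M$, then
\begin{align}
\nabla^2f&=f\Big[\Ric-\gamma+\frac{\tr\gamma-\rho}{n-1}\,g_M\Big],\label{static1}\\
\Delta f&=\frac{(n-2)\rho+\tr\gamma}{n-1}\,f.\label{static2}
\end{align}
Following Galloway and Miao \cite{GM}, we call any nontrivial solution $f$ a {\it static potential}. For a perfect fluid, $\gamma=Pg_M$. Suppose the pressure $P$ is a function of $f$. Put
\[
p=\frac{2n}{n-2},\qquad c=p+2=\frac{4(n-1)}{n-2},
\]
and make the substitution
\be\label{subst}
u=-\tfrac12\log f,\qquad g=f^{\frac2{n-2}}g_M,\qquad c\,U(u)=-f^{-\frac2{n-2}}P .
\ee
In terms of $g$, Equations \eqref{static1} and \eqref{static2} read
\be\label{ES}
\Ric=c\Big(du\otimes du+\frac2{n-2}\,U(u)\,g\Big),\qquad \Delta u=U'(u).
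\ee

These are also the Riemannian Einstein equations for a scalar field with potential $U$. When $n=4$, a nonconstant solution that tends at infinity to a local minimum of $U$ is called a {\it bounce}. Its action determines the semiclassical decay rate of that false vacuum.

Each reading of \eqref{ES} comes with a symmetry problem. A static star is expected to be spherical, and for $n=3$ this has been studied at length (cf.\ \cite{M87,BS,LM,M07}). A bounce of least action is expected to be $O(4)$-invariant. Without gravity this was proved by Coleman, Glaser and Martin \cite{CGM}; see also \cite{GNN}. Their methods need a fixed Euclidean background, and Coleman and De Luccia \cite{CDL} took the symmetry as an assumption when they included gravity. To our knowledge it has remained an assumption; see \cite{MW,OSY} for physical evidence.

The second problem is tied to the boost-type Killing fields of \cite{GM}. Under the dominant energy condition, an asymptotically flat $3$-manifold with an unbounded static potential is Euclidean \cite{GM,CCE}. Scalar fields need only obey the null energy condition, and the bubble produced by an $O(4)$-invariant bounce is a nonflat spacetime with boost symmetry. The question is whether the field equations force this symmetry.

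We show that they do for a class of potentials that contains the quartic ones. Section 2 describes the class and derives a consequence of the positive mass theorem. In Section 3 we show that the maximum of $|\nabla u|^2$ over the level sets of $u$ obeys a second order differential inequality, and from it we construct a conformal factor depending only on $u$; cf.\ Theorem \ref{thm-factor}. In Section 4 we conclude that there is at most one solution and that it is $O(n)$-invariant; cf.\ Theorem \ref{thm-main}. The applications to bounces and to stars are Corollaries \ref{cor-bounce} and \ref{cor-star}. The general plan comes from three-dimensional work of Masood-ul-Alam, Lindblom, Beig and Simon, as explained in Remark \ref{rem-credit}. Arbitrary potentials and de Sitter false vacua are not covered.

\section{Preliminaries}

Throughout, $U$ is a continuous function on an interval $[0,\ell)$, and $U_0=U(0)$. We assume there is an $a\in(0,\ell)$ such that $U$ is smooth on $[0,a]$ and on $(a,\ell)$, that $U'<0$ on $(a,\ell)$, and that $U'$ has a finite limit at $a$ from the right. We also assume one of the following.
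\begin{enumerate}
\item[(F)] $U_0=0$. Either $U\equiv0$ on $[0,a]$, or else $U'(0)=0<U''(0)$ and $U'>0$ on $(0,a)$. Moreover,
\be\label{sub}
(p-1)U'^2-p\,UU''+p^2U^2\ge0\quad\text{wherever } UU'>0 .
\ee
\item[(H)] $n=4$, $U_0=-\frac12$, and $U'(s)=4\lambda s(s-a)(s-\ell)$ with $\lambda>0$ and $\ell^2\le\frac16$.
\end{enumerate}
The value of $U_0$ in (H) only fixes the unit of length.

The {\it model space} is $\R^n$ in case (F), with $r=|x|$. In case (H) it is $\mathbb H^4$, with the metric $(1+r^2)^{-1}dr^2+r^2g_{S^3}$. We denote its metric by $g_0$ and its scalar curvature by $R_0=cpU_0$. We set $N=n-2$ in case (F) and $N=4$ in case (H).

A complete connected manifold $(M,g)$ without boundary is {\it asymptotic to the model} if the complement of a compact set is identified with $\{r>r_0\}$, and $g-g_0$ lies there in the weighted H\"older space $C^{2,\alpha}_{-\tau}$ for some $\tau>N/2$. Decreasing $\tau$, we take $\tau<n-2$ in case (F) and $\tau<3$ in case (H).

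By a {\it solution} we mean such a manifold together with a function $u$ that satisfies \eqref{ES} and
\[
0<u<\ell,\qquad u\to0\ \text{ at infinity}.
\]
To allow for the surface of a star, we require $g$ and $u$ to be smooth, and the second equation in \eqref{ES} to hold, only where $u\ne a$. Globally we require that $g\in C^{2,\alpha}$ and $u\in C^{1,1}$, and that the mean curvature of the level sets of $u$ extend continuously to $\{\nabla u\neq0\}$. The last condition is automatic if $u\in C^2$. We write $s_*=\max u$.

Let $\m(g)$ be the ADM mass in case (F), and the time component of the mass vector of \cite{CH} in case (H). It is defined when $R-R_0=O(r^{-n-\epsilon})$ for some $\epsilon>0$. We use two facts about it.
\begin{enumerate}
\item[(M1)] $\m(g)$ is a constant multiple of
\[
\lim_{r\to\infty}\int_{S_r}\Big(\Ric-\frac12Rg+\frac{n-2}{2n}R_0\,g\Big)(X,\nu),
\]
where $\nu$ is the unit normal of the coordinate sphere $S_r$, and $X$ is the radial vector field with $|X|_{g_0}=r$ \cite{MT,Her}.
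\item[(M2)] If $R\equiv R_0$, then $\m(g)\ge0$, with equality only if $(M,g)$ is the model space.
\end{enumerate}
Fact (M2) is a case of the positive mass theorem. See \cite{SY79,Wit,SY22} for (F), and \cite{Wang,CH,ACG,CD,HJM} for (H).

\begin{lma}\label{lma-basic}
Let $(M,g,u)$ be a solution. Then $s_*>a$ and $\m(g)=0$. At infinity, $|\nabla u|\to0$ and $u^2=o(r^{-N})$.
\end{lma}

\begin{proof}
If $s_*\le a$, then $u$ is subharmonic and has an interior maximum. So $u$ is constant, which is impossible.

Suppose $U\equiv0$ on $[0,a]$. Near infinity $u$ is harmonic and $r^{-\tau}$ is superharmonic. Hence $u=O(r^{-\tau})$, $\nabla u=O(r^{-\tau-1})$ and $\Ric=O(r^{-2\tau-2})$.

In the other cases, $\Delta u\ge\mu u$ near infinity for some $\mu>0$. We have $\Delta r^{-k}=o(r^{-k})$ for every $k>0$ in case (F), and for $k=3$ in case (H). The maximum principle and interior estimates give $u+|\nabla u|=O(r^{-k})$. Also $U(u)-U_0=O(u^2)$.

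Thus in every case $u^2=o(r^{-N})$ and $\Ric-\frac{R_0}{n}g=O(r^{-n-\epsilon})$ for some $\epsilon>0$. By (M1), $\m(g)=0$.
\end{proof}

The next proposition says that no conformal factor close to $1$ at infinity can raise the scalar curvature above $R_0$.

\begin{prop}\label{prop-pmt}
Let $(M,g,u)$ be a solution. Suppose $\Psi\ge1$ is a $C^1$ function with $\Psi-1=O(u^2)$ and
\be\label{super}
-c\Delta\Psi+R\Psi-R_0\Psi^{p-1}\ge0
\ee
in the weak sense. Then equality holds in \eqref{super}, and $(M,\Psi^{p-2}g)$ is isometric to the model space.
\end{prop}

\begin{proof}
Near infinity, $\Delta r^{-\tau}\le-\epsilon r^{-\tau-2}$ in case (F) and $\Delta r^{-\tau}\le-\epsilon r^{-\tau}$ in case (H), for some $\epsilon>0$. In these two cases $R-R_0$ is $O(r^{-\tau-2})$ and $O(r^{-\tau})$ respectively. So for large $A$ the function $\max\{1-Ar^{-\tau},0\}$, extended by zero, is a weak subsolution of
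\[
-c\Delta\varphi+R\varphi=R_0\varphi^{p-1}.
\]
It lies below the supersolution $\Psi$. Solving on an exhaustion of $M$, we obtain a solution $\varphi$ between the two. It is positive by the strong maximum principle, and $\varphi-1\in C^{2,\alpha}_{-\tau}$ by the Schauder estimates. The metric $g_1=\varphi^{p-2}g$ is asymptotic to the model and has scalar curvature $R_0$.

Let $\zeta(r)$ be the mean of $\varphi-1$ over $S_r$ with respect to $g_0$. Since $\m(g)=0$, the definition of the mass shows that $\m(g_1)$ is a positive multiple of
\[
-\lim_{r\to\infty}r^{n-1}\zeta'\quad\text{in case (F)},\qquad
-\lim_{r\to\infty}r^{6}\Big(\frac{\zeta}{\sqrt{1+r^2}}\Big)'\quad\text{in case (H)}.
\]
Integrating from infinity gives
\be\label{mean}
\zeta=\big(C\,\m(g_1)+o(1)\big)\,r^{-N},\qquad C>0 .
\ee
On the other hand, $\varphi-1\le\Psi-1=o(r^{-N})$. Hence $\m(g_1)\le0$. By (M2), $\m(g_1)=0$ and $(M,g_1)$ is the model space.

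It remains to show that $z=\Psi/\varphi-1\ge0$ vanishes. By conformal covariance, \eqref{super} gives $\Delta_{g_1}z\le0$ in case (F), and
\[
\Delta_{g_1}z\le2(z+1)(z+2)z=(4+O(r^{-\tau}))z
\]
in case (H). If $z\not\equiv0$, then $z>0$. For small $\delta>0$, the function $r^{-N}+r^{-N-\delta}$ is a subsolution of the same linear equation near infinity. Hence $z\ge\epsilon r^{-N}$ there for some $\epsilon>0$. But by \eqref{mean}, the mean of $\Psi-\varphi$ over $S_r$ is $o(r^{-N})$. Therefore $\Psi=\varphi$.
\end{proof}

\section{Level sets and conformal factors}

In this section $(M,g,u)$ is either a solution or the disjoint union of two solutions with the same $U$. The second case will be used for uniqueness. For $0<s<s_*$, define
\[
W(s)=\max_{\{u=s\}}|\nabla u|^2 .
\]
Our goal is the following theorem.

\begin{thm}\label{thm-factor}
There is a Lipschitz function $\psi$ on $[0,s_*]$ with the following properties.
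\begin{enumerate}
\item[(i)] $\psi(s)=1+O(s^2)$, and $\psi'$ is positive and locally Lipschitz on $(0,s_*)$.
\item[(ii)] $\Psi=\psi(u)$ is $C^1$ and satisfies \eqref{super}.
\item[(iii)] Every interval $(a,a+\delta)$ contains an open interval $J$ such that $|\nabla u|^2=W(u)$ on $u^{-1}(J)$, in each component of $M$ on which equality holds in \eqref{super}.
\end{enumerate}
\end{thm}

We begin with three lemmas. The first shows that $W$ obeys, as an inequality, the equation that governs spherically symmetric solutions.

\begin{lma}\label{lma-W}
The function $W$ is positive and locally Lipschitz on $(0,s_*)$. It tends to $0$ as $s\to0$, and $W\le C(s_*-s)$ near $s_*$. Define $h$ by
\be\label{Weq}
W'=2U'+c\,h ,
\ee
using right derivatives. Then $h$ is locally bounded. On each compact interval not containing $a$, the function $h+Cs$ is nondecreasing for some $C$. Almost everywhere,
\be\label{hineq}
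h'\ge\frac{(ph+U')\,h}{W}+2W+(p-2)U .
\ee
Finally,
\be\label{jump}
\limsup_{s\uparrow a}h\le\liminf_{s\downarrow a}h .
\ee
\end{lma}

\begin{proof}
If $s\ge a$, then $u$ is superharmonic on $\{u>s\}$. If $s<a$, it is subharmonic on $\{u<s\}$. Choose a coordinate ball in this open set that touches its boundary. Hopf's lemma gives $\nabla u\neq0$ at the point of contact, so $W(s)>0$.

By compactness $W$ is upper semicontinuous. It is lower semicontinuous because $\nabla u\ne0$ at the points where the maximum is attained. The limit at $0$ follows from Lemma \ref{lma-basic}. The bound near $s_*$ is the estimate $|\nabla w|^2\le Cw$ for the nonnegative $C^{1,1}$ function $w=s_*-u$.

Where $v=|\nabla u|\ne0$, let $\nu=-\nabla u/v$. Let $A$ and $H=\operatorname{div}\nu$ be the second fundamental form and the mean curvature of the level set $\Sigma$. Along the integral curves of $\nabla u/v^2$, parametrized by the value of $u$, we have for $u\neq a$
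\be\label{evol}
(v^2)'=2U'+2Hv,\qquad
H'=\Delta_\Sigma\frac1v+\frac{|A|^2+\Ric(\nu,\nu)}{v}.
\ee
The first formula follows from $\Delta u=\nabla^2u(\nu,\nu)-Hv$. The second is the variation of the mean curvature under the normal speed $-1/v$.

Call $x$ a {\it maximum point} if $v(x)^2=W(u(x))>0$. For such $x$, let $e_x(t)$ be the value of $v^2-2U(u)$ at level $t$ on the integral curve through $x$. Put $E=W-2U$. Then
\[
e_x\le E,\qquad e_x(u(x))=E(u(x)),\qquad e_x'=2Hv .
\]
Over a compact interval of levels, the maximum points form a compact subset of $\{\nabla u\ne0\}$. So the $e_x$ are defined on intervals of uniform length, and their derivatives are bounded and equicontinuous. It follows that $E$ is locally Lipschitz, and that $E'(s)=e_x'(s)$ whenever $E$ is differentiable at $s=u(x)$.

If the interval avoids $a$, the $e_x''$ are uniformly bounded as well. Then $E+Cs^2$ has a local supporting line at every point, so it is convex. Since $E'=ch$, this gives the monotonicity statement.

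At almost every $s$, the function $E$ has a second order expansion, and then $E''\ge e_x''$ for a maximum point $x$ of level $s$. At $x$ we have $\Delta_\Sigma(1/v)\ge0$, and $|A|^2\ge H^2/(n-1)$. By \eqref{evol} and \eqref{ES},
\[
\frac12e_x''=vH'+Hv'\ge\frac n{n-1}H^2+\frac{U'H}{v}+c\Big(W+\frac{p-2}{2}U\Big).
\]
Substituting $Hv=ch/2$ gives \eqref{hineq}.

Lastly, fix a maximum point $z$ of level $a$. Let $x$ be a maximum point of level $s$, where $E'(s)$ exists. As $s\to a$,
\[
(e_z'(a)+o(1))(s-a)\le E(s)-E(a)\le e_x(s)-e_x(a)=(E'(s)+o(1))(s-a).
\]
Dividing by $s-a$ on either side of $a$ gives \eqref{jump}.
\end{proof}

To a positive function $\psi(s)$ we associate the functions
\[
y=\frac{\psi'}{\psi},\qquad \omega=y'+y^2-1,\qquad G=U-U_0\psi^{p-2},\qquad \theta=pG-U'y .
\]
By \eqref{ES}, $R=c(|\nabla u|^2+pU)$. Hence $\Psi=\psi(u)$ satisfies
\be\label{scal}
-c\Delta\Psi+R\Psi-R_0\Psi^{p-1}=c\,\Psi\,\big(\theta-\omega|\nabla u|^2\big).
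\ee
We therefore want $\theta\ge0$ and $W\omega\le\theta$. We will solve the ordinary differential equation
\be\label{ode}
W\omega=\min\Big\{\theta,\ \frac p2W+y\max\{-U',0\}\Big\}.
\ee
The second entry serves only to limit the growth of $y$. When $y\ge0$, it is positive, so $\omega$ has the sign of $\theta$, and $W\omega=\theta$ wherever $\theta\le0$.

\begin{lma}\label{lma-Q}
Let $\psi$ solve \eqref{ode}, with $y\ge0$, on a subinterval of $(0,s_*)$ not containing $a$. Set
\[
Q=2yh-(1+y^2)W+2G,\qquad k=\frac{ph}{W}-2y .
\]
Then $e^{-\int k}\min\{Q,0\}$ is nondecreasing.
\end{lma}

\begin{proof}
Write $y'=1-y^2+\theta/W-D$, where $D\ge0$. We have $G'=U'+(p-2)y(G-U)$. Almost everywhere,
\[
Q'=2y'(h-yW)+2yh'-(1+y^2)W'+2G' .
\]
Insert \eqref{Weq} and \eqref{hineq}. The terms containing $U'$ or $U$ explicitly cancel, and we obtain
\begin{align*}
Q'+2D(h-yW)\ge{}&\frac{2pyh^2+2pGh}{W}-\big(p(1+y^2)+4y^2\big)h\\
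&+2y(1+y^2)W-4yG\\
={}&kQ .
\end{align*}
If $D>0$, then \eqref{ode} implies $2G>W$. If also $Q<0$, then the identity
\[
Q=y(2h-yW)+2G-W
\]
shows that $y>0$ and $h<yW$. Hence $Q'\ge kQ$ almost everywhere on $\{Q<0\}$.

The function $e^{-\int k}\min\{Q,0\}$ thus has nonnegative derivative almost everywhere. By Lemma \ref{lma-W} and the sign of $y$, it is locally the sum of a nondecreasing function and a Lipschitz function. So it is nondecreasing.
\end{proof}

The third lemma is the only place where \eqref{sub} and the quartic form in (H) are used. It restricts the direction in which $\theta$ can change sign.

\begin{lma}\label{lma-cross}
\begin{enumerate}
\item[(i)] Suppose $0\le y\le(1+\frac p2)s$ and $\omega\le0$ on $[s_0,s_1]\subset(0,a)$. If $\theta(s_0)\ge0$, then $\theta(s_1)\ge0$.
\item[(ii)] Suppose $y>0$ and $\omega=0$ on $[s_1,\ell)$, where $s_1>a$. In case (H), suppose also that $\psi\ge\cosh s$ there. If $\theta(s_1)<0$, then $\theta<0$ on $[s_1,\ell)$.
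\end{enumerate}
\end{lma}

\begin{proof}
Consider case (F). Where $UU'>0$, put $y_*=pU/U'$. Then $\theta=U'(y_*-y)$, and \eqref{sub} says exactly that
\be\label{ystar}
y_*'\ge1-y_*^2 .
\ee
In (i), either $U\equiv0$ and $\theta\equiv0$, or $UU'>0$. In the latter case $y'\le1-y^2$, so \eqref{ystar} preserves the inequality $y\le y_*$. In (ii), $\theta(s_1)<0$ forces $U(s_1)<0$. So $UU'>0$ on $[s_1,\ell)$, and \eqref{ystar} preserves the inequality $y<y_*$.

Now consider case (H), where $p=4$. With $F=U_0-U$,
\be\label{thetaH}
\theta=2(\psi^2-1)-4F+F'y,\qquad \theta'=4y\psi^2-4F'+F''y+F'y' .
\ee
In (i) we have $F'=-U'\le0$ and $y'\le1$, so $\theta'\ge3U'-U''y$. This is nonnegative for $0\le y\le3s$, because $U'\ge0$ and
\[
U'-sU''=4\lambda s^2(a+\ell-2s)\ge0\quad\text{on }(0,a).
\]

For (ii) it suffices to show that $\theta'<0$ at every zero of $\theta$. Here $F'>0$. At a zero, the bound $\psi\ge\cosh s$ gives
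\[
4\psi^2\le4(\psi^2-1)\coth^2s\le(8F-2F'y)(1+s^{-2})\le\frac{8F-2F'y}{s^2}+8F .
\]
Let $\beta=\frac43\lambda(a+\ell)$ be the coefficient of $s^3$ in $F$. As $F$ is a combination of $s^2$, $s^3$ and $s^4$, we have $8F/s+sF''=5F'-\beta s^2$. With $Y=y/s$, Equation \eqref{thetaH} now gives
\[
\theta'\le-F'(2Y^2-5Y+3)+Y(8sF-\beta s^2)\le Y\Big(\frac{F'}6+8sF-\beta s^2\Big).
\]
The last step uses $2Y^2+3\ge2\sqrt6\,Y$ and $5-2\sqrt6<\frac16$. On $[0,\ell]$ we have $F'\le4\lambda s^2(\ell-s)$, and hence $F\le\lambda s^3(\frac43\ell-s)$. Since $\beta>\frac43\lambda\ell$ and $\ell^2\le\frac16$,
\[
\frac{F'}6<\frac12\beta s^2,\qquad 8sF\le\frac{32}9\lambda\ell^3s^2<\frac49\beta s^2 .
\]
Therefore $\theta'<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-factor}]
We first construct $\psi$ on $[0,a]$. For small $\epsilon>0$, let $\psi_\epsilon$ solve \eqref{ode} with $\psi=1$ and $y=0$ at $s=\epsilon$. As long as $s<a$ and $y\ge0$, we have $\psi\ge1$ and $G\ge U-U_0\ge0$. So $y'\ge1$ at any zero of $y$, while $y'\le1+\frac p2$ always. Thus $\psi_\epsilon$ exists on $[\epsilon,a]$, with $0\le y\le(1+\frac p2)s$.

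We have $\theta(\epsilon)\ge0$. If $\theta(s_1)<0$ for some $s_1<a$, let $s_0$ be the last zero of $\theta$ before $s_1$. Then $\omega\le0$ on $[s_0,s_1]$, which contradicts Lemma \ref{lma-cross} (i). Hence $\theta\ge0$ and $0\le\omega\le\frac p2$ on $[\epsilon,a)$.

Next, $Q(\epsilon)\ge-W(\epsilon)$. Since $U'\ge0$ on $(0,a)$, Equation \eqref{Weq} gives $k\le\frac pc\,W'/W$. By Lemma \ref{lma-Q},
\be\label{Qeps}
Q(s)\ge-W(\epsilon)^{2/c}\,W(s)^{p/c},\qquad \epsilon\le s<a .
\ee
The functions $\psi_\epsilon$, extended by $1$ to $[0,\epsilon]$, are bounded in $C^{1,1}[0,a]$. Along a sequence $\epsilon\to0$ they converge in $C^1$ to a solution $\psi$ of \eqref{ode} on $(0,a)$, with $\psi(0)=1$. Since $W(\epsilon)\to0$, this solution satisfies
\be\label{outer}
\tanh s\le y\le(1+\tfrac p2)s,\qquad \theta\ge0,\qquad Q\ge0\qquad\text{on }(0,a).
\ee

Now continue $\psi$ past $a$ as a $C^1$ solution of \eqref{ode}. We claim that it exists on $(0,s_*)$ with $y>0$. While $y>0$ we have $y'\le1+\frac p2+|U'|y/W$, so $y$ cannot blow up before $s_*$. Suppose that $y$ first vanishes at some $s_1\in(a,s_*)$. By \eqref{jump} and \eqref{outer}, $\liminf_{s\downarrow a}Q\ge0$. Since $k$ is bounded near $a$, Lemma \ref{lma-Q} gives $Q\ge0$ on $(a,s_1)$. Letting $s\to s_1$, we find $2G\ge W>0$ at $s_1$. Then $\theta(s_1)>0$ and $y'(s_1)>1$, which is impossible at a first zero. This proves the claim.

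We claim next that $\theta\ge0$ on $(a,s_*)$. Suppose instead that $\theta(s_1)<0$ for some $s_1\in(a,s_*)$. In case (H) we can choose $s_1$ so that also
\be\label{above}
y(s_1)>\tanh s_1,\qquad \psi(s_1)>\cosh s_1 .
\ee
Indeed, in that case $\theta(a)=4G(a)>0$. So $\omega$ is nonnegative, and somewhere positive, up to $s_0=\inf\{s:\theta(s)<0\}$. Thus \eqref{above} holds at $s_0$, and we take $s_1$ close to $s_0$.

Let $\psi_1$ solve $\psi_1''=\psi_1$, with the same value and derivative as $\psi$ at $s_1$. Let $y_1$ and $\theta_1$ be its associated functions. Lemma \ref{lma-cross} (ii) applies to $\psi_1$, so $\theta_1\le-\delta<0$ on $[s_1,s_*]$. As long as $\theta<0$, we have $y'<1-y^2$, and hence $y\le y_1$ and $\psi\le\psi_1$. Since $U'<0$ and $U_0\le0$, this gives $\theta\le\theta_1$. By continuity, $\theta\le-\delta$ on all of $[s_1,s_*)$. Then
\[
y'\le1-\frac{\delta}{W}.
\]
By Lemma \ref{lma-W}, $1/W$ is not integrable at $s_*$. So $y\to-\infty$, contradicting $y>0$. This proves the second claim.

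We now make $y$ bounded. If it is not, choose $s_2$ close to $s_*$ with $y(s_2)$ large, and on $[s_2,s_*]$ replace $\psi$ by the solution of $\omega=0$ with the same data at $s_2$. The new $y$ is bounded and satisfies $1/y\le1/y(s_2)+s_*-s_2$. Since $U'(s_*)<0$, we still have $\theta\ge pU-U'y>0$ on $[s_2,s_*]$. In either case $\psi$ satisfies (i), and
\be\label{final}
0\le W\omega\le\theta
\ee
except at the levels $a$ and $s_2$.

The function $\Psi=\psi(u)$ is $C^1$ on $M$ and locally $C^{1,1}$ on $\{u<s_*\}$. By \eqref{scal} and \eqref{final},
\be\label{defect}
-c\Delta\Psi+R\Psi-R_0\Psi^{p-1}\ge c\,\Psi\,\theta(u)\Big(1-\frac{|\nabla u|^2}{W(u)}\Big)\ge0
\ee
off the levels $a$, $s_2$ and $s_*$. The last two level sets have measure zero, since $\Delta u<0$ on them. Almost everywhere on $\{u=a\}$, the left side of \eqref{defect} equals $cp\Psi G(a)\ge0$. So \eqref{super} holds weakly on $\{u<s_*\}$.

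To cross the level $s_*$, multiply a nonnegative test function by a piecewise linear function of $u$ that equals $1$ for $u\le s_*-2\delta$ and $0$ for $u\ge s_*-\delta$. The term in which this cutoff is differentiated is at most
\[
\frac C\delta\int_{\{\delta<s_*-u<2\delta\}}|\nabla u|^2\le C'\operatorname{Vol}\{\delta<s_*-u<2\delta\},
\]
which tends to $0$ with $\delta$. This proves (ii).

By \eqref{defect}, (iii) holds for any interval $J$ near $a$ on which $\theta>0$. If $U\not\equiv0$ on $[0,a]$, then $\theta\ge pG>0$ just above $a$. If $U\equiv0$ on $[0,a]$ and $\theta$ vanished on $(a,a+\delta)$, then $U'=pU/y$ there. Since $y(a)>0$ and $U(a)=0$, this would force $U\equiv0$ on $(a,a+\delta)$, whereas $U'<0$. This proves (iii).
\end{proof}

\begin{remark}\label{rem-credit}
The plan of bounding the gradient by a function of the potential, and then applying the positive mass theorem after a conformal change depending on the potential, was developed for three-dimensional stars by Masood-ul-Alam, Lindblom, Beig and Simon \cite{M87,BS,LM}. It goes back to Bunting and Masood-ul-Alam \cite{BM}, whose conformal factor is $\psi=\cosh s$ in the present variables. In \cite{BS,LM} the gradient is compared with that of an exact spherical solution by means of a Robinson-type identity. Here no comparison solution is used. Its role is played by $W$ itself, through Lemmas \ref{lma-W} and \ref{lma-Q}, which hold in all dimensions and allow $U$ and $U'$ to change sign. On a spherical solution, $Q$ is a positive multiple of the Hawking mass of the level sets in the metric $\Psi^{p-2}g$.
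\end{remark}

\section{Rigidity properties of bounces and stars}

We now prove the main theorem and then specialize it to the two settings described in the introduction.

\begin{thm}\label{thm-main}
Assume $U$ satisfies {\rm(F)} or {\rm(H)}, and let $(M,g,u)$ be a solution. Then $M$ is diffeomorphic to $\R^n$, and
\[
g=dt^2+\varrho(t)^2g_{S^{n-1}},\qquad u=u(t),
\]
where $t$ is the distance from a point and $du/dt<0$ for $t>0$. Moreover, any two solutions with the same $U$ differ by an isometry.
\end{thm}

\begin{proof}
By Theorem \ref{thm-factor} and Proposition \ref{prop-pmt}, we may identify $M$ with the model space, in such a way that $g=\sigma(u)^{-2}g_0$ with $\sigma=\psi^{2/(n-2)}$. As $g_0$ is Einstein, \eqref{ES} gives
\be\label{hess}
\nabla_0^2\,\sigma(u)=\frac c{n-2}\,\sigma(u)\,du\otimes du\quad\text{modulo multiples of }g_0 .
\ee
Since $\sigma'>0$, we can define an increasing function $\Phi$ on $(0,s_*)$ by
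\[
\frac{\Phi''}{\Phi'}=\frac1{\sigma'}\Big(\sigma''-\frac c{n-2}\,\sigma\Big).
\]
Then \eqref{hess} says that the Hessian of $\Phi(u)$ is a multiple of $g_0$ on $\{u<s_*\}$.

Let $\Omega$ be the unbounded component of this set. On $\Omega$, the function $\Phi(u)$ has the form $A|x|^2+B\cdot x+C$ in case (F). In case (H) it is an affine function on the hyperboloid $\mathbb H^4\subset\R^{4,1}$. It is not constant, and it has a limit, possibly infinite, at infinity. Therefore $A\ne0$ in the first case, and the linear part is timelike in the second. So on $\Omega$, $u$ is a function of the $g_0$-distance $d$ from a point, and $\partial_du<0$ for $d>0$. Since $u=s_*$ on $\partial\Omega$, we have $\Omega=\{d>d_0\}$ for some $d_0\ge0$.

Let $S(d)=d$ in case (F) and $S(d)=\sinh d$ in case (H). By \eqref{hess}, $\partial_d\sigma(u)/S(d)$ is nondecreasing. It is also negative, so it stays below a negative constant as $d\downarrow d_0$. But $\partial_d\sigma(u)\to0$ there, because $u$ attains its maximum and $\sigma'$ is bounded. Hence $d_0=0$, and the first assertion follows.

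Now let two solutions be given. Both are spherically symmetric, so $|\nabla u|^2=W_i(u)$ on the $i$-th one. Apply Theorem \ref{thm-factor} to their disjoint union, and Proposition \ref{prop-pmt} to each component. By Theorem \ref{thm-factor} (iii), $W_1=W_2$ on an open interval.

For a spherical solution, $h$ is continuous and equality holds in \eqref{hineq}. Together with \eqref{Weq}, this is a first order system for $(W,h)$ that is locally Lipschitz in the unknowns while $W>0$. Hence $W_1=W_2$ wherever both are defined. Each $W_i$ is positive below the maximum of $u$ and tends to zero there, so the two maxima agree. Finally,
\[
g=W_i^{-1}du^2+\varrho^2g_{S^{n-1}},
\]
and the Gauss equation
\[
(n-1)(n-2)\varrho^{-2}=R-2\Ric(\nu,\nu)+\frac{n-2}{n-1}H^2
\]
expresses $\varrho$ in terms of $W_i$, $h$ and $U$. So the two solutions are isometric.
\end{proof}

Our first application is to the assumption of Coleman and De Luccia. Below, $\kappa$ is $8\pi$ times Newton's constant, so that $\kappa^{-1/2}$ is the reduced Planck mass.

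\begin{cor}\label{cor-bounce}
Let $\kappa>0$, and let $V$ be a quartic polynomial with local minima $\phi_+$ and $\phi_-$ such that $V(\phi_-)<V(\phi_+)\le0$. If $V(\phi_+)<0$, assume that $\kappa(\phi_+-\phi_-)^2\le1$. Let $(M^4,g,\phi)$ be smooth and satisfy
\[
\Ric=\kappa\big(d\phi\otimes d\phi+V(\phi)g\big),\qquad \Delta\phi=V'(\phi),\qquad \phi\to\phi_+\ \text{ at infinity}.
\]
Suppose $(M,g)$ is asymptotic to $\R^4$ if $V(\phi_+)=0$, and to the hyperbolic space with Einstein constant $\kappa V(\phi_+)$ otherwise.

If $\phi$ is constant, then $(M,g)$ is that space. If not, then $M$ is diffeomorphic to $\R^4$, the pair $(g,\phi)$ is $O(4)$-invariant, and up to isometry it is the only such solution.
\end{cor}

\begin{proof}
Set $u=\pm\sqrt{\kappa/6}\,(\phi-\phi_+)$ and $U=\kappa V/6$, with the sign chosen so that $\phi_-$ corresponds to a value $\ell>0$. Then \eqref{ES} holds, and $U'=4\lambda s(s-a)(s-\ell)$ with $\lambda>0$ and $0<a<\ell$. If $U_0<0$, we rescale $g$ so that $U_0=-\frac12$. This changes neither $u$ nor $\ell$.

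Since $U'<0$ for $s<0$ and $U'>0$ for $s>\ell$, the maximum principle gives $0\le u\le\ell$. By the strong maximum principle, either $u\equiv0$ or $0<u<\ell$. In the first case (M1) and (M2) show that $(M,g)$ is the model space. In the second case we only need to check the hypotheses on $U$ in Theorem \ref{thm-main}.

If $U_0<0$, then $\ell^2\le\frac16$, so (H) holds. If $U_0=0$, then $U$ has a double root at $0$ and $U(\ell)<0$. So its four roots $r_1,\dots,r_4$ are real. With $t_i=1/(s-r_i)$,
\[
3U'^2-4UU''=U^2\Big(4\sum_it_i^2-\Big(\sum_it_i\Big)^2\Big)\ge0
\]
by the Cauchy--Schwarz inequality. Since $p=4$, this implies \eqref{sub}, and (F) holds.
\end{proof}

For the second application, we define a {\it static star} as follows. It is a manifold $(M,g_M)$ asymptotic to $\R^n$, with a static potential $f>0$ that tends to $1$ at infinity, and with $\gamma=Pg_M$. The pressure $P$ is continuous, and the body $B=\{P>0\}$ is nonempty, bounded and connected. Outside $B$ we have $\rho=P=0$. Inside $B$ we have $\rho=\rho(P)$. Here the equation of state is smooth and positive on an interval $(0,P_1)$ containing the values of $P$ in $B$, and it has a finite limit at $0$.

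We impose the usual junction conditions. That is, $g_M$ and $f$ are $C^{1,1}$, they are smooth off $\partial B$, and the mean curvature of the level sets of $f$ is continuous where $\nabla f\ne0$. Equations \eqref{static1} and \eqref{static2} hold almost everywhere.

\begin{cor}\label{cor-star}
Let $n\ge3$, and suppose the equation of state satisfies
\be\label{eos}
P(\rho+P)\frac{d\rho}{dP}\le\frac{n+2}{2n}\,\rho^2\quad\text{on }(0,P_1).
\ee
Then every static star is spherically symmetric, with $M$ diffeomorphic to $\R^n$ and $B$ a ball. It is determined by the equation of state and the value of $f$ on $\partial B$.
\end{cor}

\begin{proof}
Let $u=-\frac12\log f$. By \eqref{static2}, $f$ is subharmonic and not constant, so $u>0$. In $B$, the Bianchi identity gives $dP=2(\rho+P)\,du$. Since $B$ is connected, $u$ is bounded and $P=0$ on $\partial B$, there is a constant $a>0$ with
\[
u=a+\frac12\int_0^P\frac{dq}{\rho(q)+q}\quad\text{on }\overline B .
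\]
Outside $\overline B$ the function $f$ is harmonic, so $u\le a$ there. Thus $P$ is a function of $u$ on all of $M$.

Make the substitution \eqref{subst}. Then $U\equiv0$ on $[0,a]$, and for $s>a$,
\[
cU=-e^{(p-2)s}P,\qquad cU'=-e^{(p-2)s}(2\rho+pP)<0 .
\]
The metric $g$ is asymptotic to $\R^n$, since $f$ is harmonic near infinity. Its Ricci tensor is Lipschitz by \eqref{ES}, so $g$ is $C^{2,\alpha}$ in harmonic coordinates (cf.\ \cite{DK}). Hence $(M,g,u)$ is a solution. Differentiating once more, we find
\[
(p-1)U'^2-pUU''+p^2U^2=\frac{4e^{2(p-2)s}}{c^2}\Big((p-1)\rho^2-pP(\rho+P)\frac{d\rho}{dP}\Big).
\]
Since $(p-1)/p=(n+2)/2n$, Condition \eqref{eos} is the same as \eqref{sub}. Theorem \ref{thm-main} now applies, and $U$ depends only on the equation of state and on $a$.
\end{proof}

\begin{remark}
Condition \eqref{eos} holds for an incompressible fluid. When $d\rho/dP>0$, it says that the adiabatic index $\Gamma=\frac{\rho+P}{P}\frac{dP}{d\rho}$ satisfies
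\[
\Gamma\ge\frac{2n}{n+2}\Big(1+\frac P\rho\Big)^2 .
\]
For $n=3$, spherical symmetry was obtained under inequalities on the equation of state in \cite{BS,LM}, and for nondecreasing $\rho(P)$ in \cite{M07}. We know of no earlier result of this kind for $n\ge4$. The potential of a false vacuum has a barrier, which corresponds under \eqref{subst} to negative pressure. It therefore falls outside those results even when $n=3$.
\end{remark}

\begin{remark}
With $w=|U|^{1/p}$, Condition \eqref{sub} reads $w''\le w$. Without its last term, it is the condition $(U/U')'\ge1/p$ under which Pucci and Serrin \cite{PS} proved uniqueness of radial ground states on a fixed Euclidean background. That stronger condition is invariant under rescaling of $u$. When it holds, Theorem \ref{thm-main} therefore applies for every value of Newton's constant.
\end{remark}

\begin{remark}
Suppose $V(\phi_+)=0$ in Corollary \ref{cor-bounce}. An equatorial slice of the bounce is a nonflat, asymptotically flat $3$-manifold with metric $dt^2+\varrho^2g_{S^2}$. If $\xi$ is a linear coordinate function on $S^2\subset\R^3$, then $\varrho\,\xi$ is an unbounded static potential on this slice, for matter obeying the null energy condition. These potentials generate the boost symmetries of the bubble described in \cite{CDL}. Corollary \ref{cor-bounce} says that every bounce for such a $V$ gives rise to boost-type Killing fields in this way.
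\end{remark}

\begin{remark}
Theorem \ref{thm-main} does not assert existence, and gravity can prevent a false vacuum from decaying \cite{CDL}. Our proof yields symmetry and uniqueness together, so it cannot extend as it stands to potentials that admit several spherical solutions. The symmetry problem for those potentials remains open, as does the problem for a de Sitter false vacuum, where $M$ is compact.
\end{remark}

\end{document}
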